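\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\it Proof.}}{$\Box$\medskip}
\def\eps{{\varepsilon}}
\def\bd{{\partial}}
\def\EE{{\mathbb E}}
\def\LL{{\cal L}}
\def\R{{\cal R}}
\def\J{{\cal J}}
\def\U{{\cal U}}

\begin{document}

\title{Shallow Halfplane Ranges: A Near-Linear Bound for
Planar $k$-Sets with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $k$-set of a set $P$ of $n$ points in the plane is a subset of exactly
$k$ points that can be cut off by a halfplane. In the dual plane, the
$k$-sets correspond to portions of a level in an arrangement of lines, a
curve that separates the shallow query ranges from the deep ones. We
prove that the number of $k$-sets, and the complexity of the $k$-level,
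are $O(nk^\eps)$ for every $\eps>0$. This confirms a 1973 conjecture of
Erd\H{o}s, Lov\'asz, Simmons and Straus, and improves Dey's bound
$O(nk^{1/3})$. It has the following consequences:\footnote{As usual,
$O^*(n^c)$ stands for $O(n^{c+\eps})$ for every $\eps>0$, with a constant
that depends on $\eps$.}

(i) Any level in an arrangement of $n$ lines can be constructed in
$O^*(n)$ time.

(ii) For any prescribed $k\ge1$, a structure of size $O(nk^\eps)$ decides
in $O(\log n)$ time whether a query halfplane contains at most $k$ points
of $P$.

(iii) A ham-sandwich cut of $n$ points in three dimensions can be found
in $O^*(n)$ time.

The proof builds a partition tree on a hypothetical extremal level, and
applies to it a commutator argument of a kind used in ergodic theory.
\end{abstract}

\section{Introduction}

This paper determines the exponent in the planar $k$-set problem.

\paragraph{Shallow ranges and levels.}
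A range is {\em $k$-shallow} with respect to a point set $P$ if it
contains at most $k$ points of $P$. Shallow ranges underlie the reporting
and emptiness structures of Matou\v{s}ek~\cite{Ma} and their
semi-algebraic extension by Sharir and Shaul~\cite{ShSh}. A theme of the
latter work is that the cost of such queries is governed by the
combinatorial complexity of unions and envelopes. For halfplanes, the
empty ranges are separated from the others by an envelope of the dual
lines, which has linear complexity. When emptiness is replaced by a
threshold $k$, the envelope becomes a {\em level}, the graph of the $k$-th
smallest of $n$ linear functions. Even for this simplest family of
ranges, the complexity of the separating curve has been an open question
for over fifty years.

\paragraph{The $k$-set problem.}
Equivalently, one asks how many {\em $k$-sets}, subsets of size $k$ cut
off by an open halfplane, a set of $n$ points can have.
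Lov\'asz~\cite{Lo} and Erd\H{o}s et al.~\cite{ELSS} proved the bound
$O(nk^{1/2})$, and the latter paper conjectured that the truth is
$O(n^{1+\eps})$ for every $\eps>0$. Pach, Steiger and
Szemer\'edi~\cite{PSS} saved a factor of $\log^*k$, and Dey~\cite{Dey}
obtained $O(nk^{1/3})$, the best published bound known to us. In the other
direction, T\'oth~\cite{To} constructed sets with
$ne^{\Omega(\sqrt{\log k})}$ $k$-sets, for $k\le n/2$; see also
Nivasch~\cite{Ni}.

\paragraph{Our results.}
We prove the conjecture.

\begin{theorem}\label{main}
For every $\eps>0$ and $1\le k<n$, a set of $n$ points in the plane has
$O(nk^\eps)$ $k$-sets, and the $k$-level in an arrangement of $n$ lines
has $O(nk^\eps)$ vertices. The constant depends only on $\eps$.
\end{theorem}

By T\'oth's construction, $k^\eps$ cannot be replaced by a power of
$\log k$. The algorithmic consequences are given in
Section~\ref{sec:app}.

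\paragraph{Outline of the proof.}
Suppose that a level can have polynomially more vertices than there are
lines. We choose an arrangement in which this excess accumulates as fast
as possible, and build a partition tree on the contacts between the lines
and the level (Section~\ref{sec:tree}). A typical line then touches the
level in a Cantor-like set. Near each contact it crosses other such
lines, whose slopes differ from its own at many different scales
(Section~\ref{sec:sep}).

Now follow a line of slope $a$ from abscissa $x$ to abscissa $x'$, switch
to a line of slope $a'$, return to $x$, and switch back to slope $a$. The
height has changed by $(a-a')(x'-x)$. At most scales, each of these four
moves nearly preserves the distribution of the contacts. The heights of
the contacts with a given slope are therefore nearly invariant under
translation, and so they are evenly spread (Section~\ref{sec:walk}). On
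the other hand, extremality forces a typical line to nearly support the
level over a short interval. For a given slope and interval this leaves
only two possible heights, and there are too few intervals to accommodate
all the heights that must occur.

\paragraph{Related work.}
The tokens used below trace the concave and convex chains of Agarwal et
al.~\cite{AACS} and Dey~\cite{Dey}, and Lemma~\ref{cut} is a form of
Lov\'asz's lemma~\cite{Lo}. Concavity alone cannot beat the exponent
$4/3$, by a construction of Eppstein~\cite{Ep}. The additional fact that
we use, in Lemma~\ref{extreme}, is that all the chains touch one curve
without crossing it. Obtaining invariance under a commutator from a
product structure is the idea of the high entropy method of Einsiedler
and Katok~\cite{EK}. Related arguments appear in the work of
Hochman~\cite{Ho}, Orponen~\cite{Or} and Wu~\cite{Wu} on sums and
projections of fractals. We borrow ideas from these works, but none of
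their theorems.

\section{Preliminaries and notations}

Logarithms are binary, and $|I|$ denotes the length of an interval $I$.

\paragraph{Levels and swaps.}
Let $\LL$ be a set of $n$ nonvertical lines, regarded as linear
functions, and let $a_\ell$ be the slope of $\ell$. We assume that the
slopes are distinct, and that the $\binom n2$ pairs of lines meet at
distinct abscissas. As is standard, a small perturbation reduces
Theorem~\ref{main} to this case. Fix $k$. At abscissa $x$, the $k$ lowest
lines are {\em low}, the others are {\em high}, and $\gamma(x)$ is the
height of the $k$-th lowest line. A {\em swap} is a vertex at which a low
line and a high line exchange status. It lies on $\gamma$. All intervals
of abscissas are bounded, and have no vertex above an endpoint.

\paragraph{Tokens.}
Place a token on each line and sweep from left to right. At a swap the
two lines exchange their tokens, so each token is always low or always
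high. If a token moves from $\ell$ to $\ell'$ at abscissa $x$, then
\begin{equation}\label{move}
\ell'(y)-\ell(y)=(a_{\ell'}-a_\ell)(y-x),
\end{equation}
where $a_{\ell'}-a_\ell$ is negative for a low token and positive for a
high one. Hence, as we sweep an interval $I$, the slope of the line
carrying a given token is monotone. So is the height of that line at any
fixed abscissa outside the interior of $I$. Its heights at the two
endpoints of $I$ move in opposite directions.

\paragraph{Mass.}
For $G\subseteq\LL$, let $\bd(G,I)$ be the number of swaps over $I$ that
involve exactly one line of $G$. The {\em mass} of $G$ over $I$ is
$$m(G,I)=|G|+\bd(G,I).$$
A {\em visit} of a token to $G$ is a maximal subinterval of $I$ during
which it stays on lines of $G$. The mass is exactly the total number of
visits, so the following is immediate.

\begin{lemma}\label{cut}
Let $G_1,G_2,\ldots$ be disjoint subsets of $G$. If every visit to $G$
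contains at most $c$ visits to these sets altogether, then
$\sum_i m(G_i,I)\le c\,m(G,I)$.
\end{lemma}

\paragraph{The function $f(D)$.}
Partition $I$ into at most $D$ intervals $I_i$, and let $G_i$ consist of
the lines of $G$ that take part in a swap over $I_i$. Let $f(D)$ be the
supremum of $\sum_i m(G_i,I_i)/m(G,I)$, over all choices of $\LL$, $k$,
$G\ne\emptyset$, $I$ and the partition. Then $f$ is nondecreasing and
$1\le f(D)\le D$. Partitioning in two stages shows that
$f(D_1D_2)\le f(D_1)f(D_2)$. Consequently,
$$\kappa:=\lim_{D\to\infty}\frac{\log f(D)}{\log D}
=\inf_{D\ge2}\frac{\log f(D)}{\log D}\in[0,1].$$

\begin{theorem}\label{zero}
$\kappa=0$.
\end{theorem}

Taking $G=\LL$ and one interval for each swap, this shows that there are
at most $nf(n^2)=O^*(n)$ swaps. From here to the end of
Section~\ref{sec:walk} we assume that $\kappa>0$, and derive a
contradiction. We first need nearly extremal examples with few lines. An
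{\em incidence} is a pair $(\ell,I_i)$ such that $\ell$ takes part in a
swap over $I_i$.

\begin{lemma}\label{small}
For every large $D$ there are $n\le D^3$ lines, a value of $k$, and $D$
consecutive intervals, with $\Omega(nD^\kappa/\log D)$ incidences.
\end{lemma}

\begin{proof}
Take an example with $\sum_i m(G_i,I_i)\ge\frac12D^\kappa m(G,I)$, and
delete the lines outside $G$. For each swap counted by $\bd(G,I)$, add a
generic line so steep that it crosses all of $G$ in a tiny neighborhood
of the abscissa of the swap. Give it positive slope if the line of $G$
became low there, and negative slope otherwise. Let the new $k$ be the
number of lines of $G$ that were initially low, plus the number of new
lines with positive slope. Outside the tiny neighborhoods, every line of
$G$ has its old status over $I$. We thus have $n=m(G,I)$ lines and at
least $\sum_i|G_i|\ge(\frac12D^\kappa-1)n$ incidences.

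Suppose that $n>D^3$. For some $\mu\ge n/D$, the intervals with between
$\mu$ and $2\mu$ incidences account for $\Omega(nD^\kappa/\log D)$
incidences. A line incident to such an interval has rank $k$ somewhere
over it, and at most $\mu/2+1$ lines have rank within $\mu/4$ of $k$ at
its left endpoint. So we may assume that, in $\Omega(nD^\kappa/\log D)$
incidences, the rank at the left endpoint exceeds $k+\mu/4$; the case of
ranks below $k-\mu/4$ is symmetric.

Take a random sample of $D^3=pn$ lines. By the $\eps$-approximation
theorem~\cite{VC}, with probability at least $1-1/D$, the number of
sampled lines below any point differs from $p$ times the original number
by at most $pn/(20D)\le p\mu/20$. In this case, as $p\mu\ge D^2$, each of
the above incidences whose line is sampled is an incidence for level
$\lfloor p(k+\mu/8)\rfloor$ of the sample. The expected number of sampled
incidences is $\Omega(D^{3+\kappa}/\log D)$, and the failure event
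contributes at most $D^3$ to it. Hence a suitable sample exists.
\end{proof}

\section{A partition tree for an extremal level}\label{sec:tree}

Fix an integer $B$, and put
$$b=B+1,\qquad \lambda=\kappa^2/200,\qquad g=(\kappa/16)\log B.$$
We take $B$ so large that $\kappa^2\log B\ge700$ and
$\log f(b)\le\kappa(1+\kappa/100)\log B$.

Apply Lemma~\ref{small} with $D=B^L$, where $L$ tends to infinity through
powers of two. For each incidence $(\ell,I_i)$ choose the abscissa
$x\in I_i$ of a swap involving $\ell$, and call $\phi=(x,\ell)$ a
{\em flag}. We write $a_\phi=a_\ell$. The set $\Omega$ of flags satisfies
$nD^{\kappa-o(1)}\le|\Omega|\le D^4$.

Probabilities refer to a uniformly random pair $(\phi,r)$ in
$\Omega\times\{0,\ldots,L-1\}$, together with any further random choices
that are specified. Parameters are fixed while $L\to\infty$, unless stated
otherwise, and estimates are claimed for all sufficiently large $L$. In
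particular, values of $r$ within bounded distance of $0$ or $L$ can be
ignored.

\paragraph{Columns and slope nodes.}
We use two trees of intervals. In both, a child is at most half as long
as its parent.

The nodes of the first tree are called {\em columns}. Its root is the
union of the $D$ original intervals. A column of depth $r$ lies in one of
$B^r$ consecutive runs of $B^{L-r}$ original intervals. For $r<L$ we cut
it at its midpoint, and at the points where its run splits into $B$
shorter runs. It thus has at most $b$ children. After a slight
perturbation of the original endpoints, no cut passes through a vertex.
Let $I_r=I_r(\phi)$ be the column of depth $r$ that contains $x$.

The root of the second tree is an interval containing all the slopes. Let
$N(J)$ be the number of slopes in a {\em node} $J$ of this tree. We cut
$J$ into half-open intervals, at its midpoint and at a point that bisects
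its slopes. It thus has at most three children, each with at most
$\lceil N(J)/2\rceil$ slopes. This tree is infinite.

\paragraph{Pieces.}
A {\em piece} of generation $r$ is a tuple $(E,G,I,J)$. Here $I$ is a
column of depth $r$, $G$ is a set of lines with slopes in the node $J$,
and $E$ is a nonempty set of flags with abscissas in $I$ and lines in $G$.
Its {\em weight} is
$$m(G,I)\,\bigl(|G|\,N(J)\bigr)^\lambda .$$
In each generation the sets $E$ will partition $\Omega$, whereas the sets
$G$ may overlap. Generation $0$ consists of $\Omega$, $\LL$ and the two
roots. A piece is subdivided in three steps, and parts without flags are
discarded.

\smallskip\noindent
(1) Split $E$ according to the children $I'$ of $I$. In $I'$, keep only
the set $G^+$ of lines of $G$ that take part in a swap over $I'$. If
$|G^+|>\bd(G^+,I')$, call the flags of this part {\em anchored} at
generation $r$.

\smallskip\noindent
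(2) Split $G^+$ at its median slope and according to the children $J'$ of
$J$. Split it further according to the interval, in a grid of spacing
$|I'||J'|$, that contains the height of the line at the left endpoint of
$I'$. Flags follow their lines.

\smallskip\noindent
(3) In each resulting part $(E^0,G^0,I',J')$, repeat the following until
no flags remain. Choose a nonempty $G''\subseteq G^0$ and a node
$J''\subseteq J'$ containing its slopes, so as to maximize the number of
remaining flags with lines in $G''$, divided by
$m(G'',I')(|G''|N(J''))^\lambda$. Break ties in favor of a shallowest
$J''$. Remove these flags, and let them form a piece of generation $r+1$
with $G''$, $I'$ and $J''$.

\smallskip
Let $(E_r,G_r,I_r,J_r)$ be the piece of generation $r$ that contains
$\phi$, and let $j_r$ be the depth of $J_r$.

\begin{lemma}\label{basic}
For $r\ge1$ the following hold.\\
(a) All flags of one line in one column of depth $r$ belong to the same
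piece of generation $r$.\\
(b) $|G_r|\le\lceil|G_{r-1}|/2\rceil$ and $j_r>j_{r-1}$.\\
(c) Any two lines of $G_r$ differ by at most $|I_r||J_{r-1}|$ over
$I_r$.\\
(d) If $G'\subseteq G_r$ has its slopes in a node $J'\subseteq J_r$, then
the fraction of the flags of $E_r$ with lines in $G'$ is at most
$$\frac{m(G',I_r)}{m(G_r,I_r)}
\left(\frac{|G'|\,N(J')}{|G_r|\,N(J_r)}\right)^{\lambda}.$$
(e) Each of $\log(|G_r|/|G_{r+K}|)$, $\log(|E_r|/|E_{r+K}|)$ and
$j_{r+K}-j_r$ has expectation $O(K\log B)$.
\end{lemma}

\begin{proof}
Parts (a)--(c) follow from the construction, and (d) is the maximality in
step (3). The tie-breaking rule gives
$j_{r+1}\le\max\{j_r+1,\lceil\log n\rceil\}$, so
$j_L\le L+\lceil\log n\rceil$. Since $n\le B^{3L}$ and
$|\Omega|\le B^{4L}$, part (e) follows by telescoping.
\end{proof}

We note two consequences of (d) and of Lemma~\ref{cut} with $c=1$, for a
piece $(E,G,I,J)$.

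\smallskip\noindent
(F1) A set of at most $\eta|G|$ lines that are consecutive in $G$ carries
at most a fraction $\eta^\lambda$ of $E$. Here the lines are ordered by
slope, or by height at an abscissa outside the interior of $I$.

\smallskip\noindent
(F2) If $|G|\ge2^K$, a node $K$ levels below $J$ carries at most a
fraction $2^{\lambda(1-K)}$ of $E$.

\paragraph{Anchored flags.}
Extremality is used in the next lemma.

\begin{lemma}\label{anchor}
The flag $\phi$ is anchored at generation $r$ with probability at least
$1-\kappa/20-o(1)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the expectation, over the flags, of
$\log(|E|/\mbox{weight})$ for the part that currently contains the flag.
Initially $\Phi\ge(\kappa-6\lambda-o(1))L\log B$. In generation $L$ a line
has at most one flag in each column, so $\Phi\le0$.

The factor $|G|N(J)$ never increases. By concavity of the logarithm, for
a partition of $E$ into sets $E_i$ and for positive numbers $y_i$,
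\begin{equation}\label{logsum}
\sum_i\frac{|E_i|}{|E|}\log\frac{|E_i|}{y_i}\ge\log\frac{|E|}{\sum_iy_i}.
\end{equation}
In step (1), all the parts together have mass at most $f(b)\,m(G,I)$, and
the unanchored parts have total mass at most $2\bd(G,I)$. Let $y_i$ be the
mass of a part, divided by $f(b)$ if it is anchored and by $2$ otherwise.
Then $\sum y_i\le2m(G,I)$. By (\ref{logsum}), $\Phi$ drops by at most
$2+\rho_r\log f(b)$, where $\rho_r$ is the fraction of flags anchored at
generation $r$.

In step (2), a visit to $G^+$ passes through at most four slope classes.
Within each of them, by (\ref{move}), it passes monotonically through at
most two grid intervals. By Lemma~\ref{cut} and (\ref{logsum}), $\Phi$
drops by at most $3$.

In step (3), the choice $(G^0,J')$ is always available. A flag that is
removed when $u$ flags remain therefore loses at most $\log(|E^0|/u)$. The
average loss is at most $|E^0|^{-1}\sum_{u\le|E^0|}\log(|E^0|/u)<2$.

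Summing over the generations, the probability $\rho$ in question
satisfies $\rho\log f(b)+7\ge(\kappa-6\lambda-o(1))\log B$. The choice of
$\lambda$ and $B$ gives the claim.
\end{proof}

\begin{lemma}\label{extreme}
Let $\phi=(x,\ell)$ be anchored at generation $r\ge1$, let
$A\supseteq J_{r-1}$ be a node, and let $\alpha\in A$. Then
$\ell(x)-\alpha x$ is within $2|I_r||A|$ of the minimum or of the maximum
of $\gamma(y)-\alpha y$ over $y\in I_{r+1}$.
\end{lemma}

\begin{proof}
Since $|G^+|>\bd(G^+,I_{r+1})$, some token stays on lines of $G_r$
throughout $I_{r+1}$. Suppose it is low. It is then never above $\gamma$,
so Lemma~\ref{basic}(c) gives $\gamma\ge\ell-|I_r||A|$ over $I_{r+1}$. The
function $\ell(y)-\alpha y$ varies there by at most $|I_r||A|$, and
$\ell(x)=\gamma(x)$. This proves the claim with the minimum. A high token
gives the maximum.
\end{proof}

\paragraph{Active flags.}
For $\phi=(x,\ell)$, let $\pi_{r,K}(\phi)$ be the fraction of the flags of
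$\ell$ in $I_r$ that lie in $I_{r+K}$. We single out stretches of
generations along which the flags of $\ell$ branch steadily.

\begin{lemma}\label{active}
Along a subsequence of values of $L$, there are integers $W=W(L)\to\infty$
and a set of pairs $(\phi,r)$, called {\em active}, such that:\\
(a) $(\phi,r)$ is active and anchored with probability at least
$\kappa/3$.\\
(b) For fixed $s$, with probability $1-o(1)$, the pairs $(\phi,r)$ and
$(\phi,r+s)$ are both active or both inactive.\\
(c) If $(\phi,r)$ is active then $|G_{r+s}|>2^{W-s}$ for $0\le s\le W$.\\
(d) For every $\delta>0$ and every sufficiently large $K$, the probability
that $(\phi,r)$ is active and $\pi_{r,K}>2^{-gK}$ is at most $\delta$.
\end{lemma}

\begin{proof}
Put $u_r=-\log\pi_{r,1}\ge0$. Then $\sum_ru_r$ is the logarithm of the
number of flags of $\ell$. By (\ref{logsum}) its expectation is at least
$\log(|\Omega|/n)$, so $\EE u_r\ge(\kappa-o(1))\log B$. Also
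$\Pr[u_r>\log b+y]\le2^{-y}$. Hence $\EE u_r^2$ is bounded, and
$\EE\max\{u_r-\log b,0\}\le2$.

For a power of two $K$, divide the generations into consecutive groups of
length $K$, and let $u^{(K)}$ be the average of $u$ over the group
containing $r$. The numbers $M_L(K)=\EE(u^{(K)})^2$ are nonincreasing in
$K$, since
$$\EE\bigl(u^{(K)}-u^{(K')}\bigr)^2=M_L(K)-M_L(K')\qquad(K\le K').$$
Pass to a subsequence on which $M_L(K)$ tends to a limit $M(K)$ for each
$K$. Choose powers of two $W\to\infty$ so slowly that $W=o(L)$ and
$M_L(W)\to\inf_KM(K)$. Call $(\phi,r)$ active if $u^{(W)}\ge8g$, and if
$r^*\le L$ and $|G_{r^*}|\ge2$, where $r^*=W\lfloor r/W\rfloor+2W$. Then (b)
holds, and (c) follows from Lemma~\ref{basic}(b).

We have $\EE u_r\le8g+\Pr[u^{(W)}\ge8g]\log b+2$, so
$\Pr[u^{(W)}\ge8g]\ge0.45\kappa$. An anchored flag has $|G_r|\ge2$, so for
each flag the condition on $r^*$ fails in at most $2W$ of the generations
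at which it is anchored. Now (a) follows from Lemma~\ref{anchor}.

For (d), let $K'$ be the power of two in $(K/4,K/2]$. The group of length
$K'$ containing $r+K'$ lies in $[r,r+K)$. By (b) and Chebyshev's
inequality, the probability that $(\phi,r)$ is active and the average over
this group is below $4g$ is at most $(M(K')-\inf M)/(4g)^2+o(1)$. If the
average is at least $4g$, then $-\log\pi_{r,K}\ge4gK'\ge gK$.
\end{proof}

\paragraph{Crossing lines.}
Finally, the lines in a piece cross each other often.

\begin{lemma}\label{cross}
There is a constant $\chi=\chi(\lambda)\ge1$ with the following property.
Let $0<\theta\le1$, let $(E,G,I,J)$ be a piece of positive generation with
$|G|$ sufficiently large in terms of $\theta$, and let $E^*\subseteq E$
have size at least $\theta|E|$. Then, with probability at least
$(\theta/2)^\chi$, two independent random flags of $E$ both belong to $E^*$
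and their lines cross over $I$.
\end{lemma}

\begin{proof}
Put $p=\lceil2(5/\theta)^{1/\lambda}\rceil$. At each endpoint of $I$, divide
$G$ by height into $p$ consecutive groups of size at most $2|G|/p$. This
distributes the lines among the cells of a $p\times p$ array. Call a cell
heavy if its lines carry at least $\theta|E|/(2p^2)$ flags of $E^*$. The
heavy cells carry at least $\theta|E|/2$ flags. If two of them are in
strictly opposite orders at the two endpoints, then every line of one
crosses every line of the other. The probability is then at least
$(\theta/(2p^2))^2$, which is at least $(\theta/2)^\chi$ for a suitable
$\chi$.

Otherwise, the heavy cells lie on an increasing staircase path of cells.
Divide the path into maximal straight runs, giving each corner to the
earlier run. A token moves through the array in opposite directions in
the two coordinates, so the cells of the path that it meets lie in one row
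or in one column of the array. It thus makes at most two visits to runs.
Each run has at most $2|G|/p$ lines. By Lemmas~\ref{cut}
and~\ref{basic}(d), the runs carry at most a fraction
$2(2/p)^\lambda<\theta/2$ of $E$, a contradiction.
\end{proof}

\section{Separating abscissas and slopes}\label{sec:sep}

Two abscissas in different columns may be much closer to each other than
the length of one of the columns. This happens, for instance, when the
abscissas form a rapidly growing sequence, and the same can happen to
slopes. In this section we show that such behavior is rare for active
flags. The first lemma says that a line nearly determines the order of
magnitude of the distance from a given abscissa to its columns.

\begin{lemma}\label{list}
Let $\Gamma\subseteq\LL$, let $o$ be an endpoint of a column, and let
$s\ge1$. One can assign to each $\ell\in\Gamma$ a set $\Lambda(\ell)$ of
$O(s^2)$ positive numbers, so that the following holds. Let $(E,G,I,J)$ be
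a piece of positive generation, such that $G\subseteq\Gamma$,
$|G|\ge2^{-s/2}|\Gamma|$, $|G|$ is sufficiently large in terms of $s$, and
$o$ is not in the interior of $I$. Let $d_1<d_2$ be the distances from $o$
to the endpoints of $I$. Then $\Lambda(\ell)$ meets $[d_1/6,6d_2]$ for all
but a fraction $2^{16-\lambda s/(4\chi)}$ of the flags $(x,\ell)\in E$.
\end{lemma}

\begin{proof}
Give each line the coordinates $a_\ell$ and $\ell(o)$. We use the standard
pair of dyadic grids on the real line (the ``one-third trick''), with the
property that every interval lies in a member of one of the grids that is
at most six times longer. Put $M=\lceil32\chi/\lambda\rceil$.

Fix a coordinate and a grid. A grid interval $Q$ is {\em large} if it
contains the coordinates of at least $2^{-s}|\Gamma|$ lines of $\Gamma$.
Let $Q$ be large and contain the coordinate of $\ell$, and consider the
fraction of the lines in $Q$ that lie in the same half of $Q$ as $\ell$.
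Call $Q$ {\em marked} for $\ell$ if this fraction is at most $1-2^{-M}$, and
{\em thin} for $\ell$ if it is at most $2^{-M}$. Thin intervals are marked.
A line has at most $2^Ms+1$ marked intervals and at most $s/M+1$ thin ones.
Let $\Lambda(\ell)$ consist of all ratios $|Q'|/|Q|$, where $Q$ is marked
for $\ell$ in the first coordinate and $Q'$ in the second, each in either
grid.

Now fix the piece, and consider the lines for which $\Lambda(\ell)$ misses
$[d_1/6,6d_2]$. For each of the four choices of grids, list in decreasing
order the numbers $d_2|Q|$ for the thin intervals $Q$ of the first
coordinate, together with the numbers $|Q'|$ for the thin intervals $Q'$ of
the second. There are no ties. Record only the coordinate that each number
comes from. The four resulting binary words are the {\em color} of $\ell$.
There are at most $2^{8s/M+12}$ colors.

Let two such lines $\ell,\ell'$ cross over $I$, so that
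$|\ell(o)-\ell'(o)|/|a_\ell-a_{\ell'}|\in[d_1,d_2]$. For a suitable choice
of grids, the smallest grid intervals $Q$ and $Q'$ containing both lines,
in the first and second coordinates, satisfy $|Q'|/|Q|\in[d_1/6,6d_2]$. We
claim that if $Q$ and $Q'$ are both large, then the colors differ.

Indeed, neither line has both $Q$ and $Q'$ marked. Also, if one of these
intervals is unmarked for one of the lines, it is thin for the other. So we
may assume that $Q$ is thin and $Q'$ is unmarked for $\ell$, while $Q'$ is
thin and $Q$ is unmarked for $\ell'$. The two lines have the same number $i$
of thin intervals strictly containing $Q$, and the same number $i'$
strictly containing $Q'$. The $(i'+1)$-st thin interval $Q''$ of $\ell$ in
the second coordinate, if it exists, lies strictly inside $Q'$. Hence
$|Q''|/|Q|<6d_2$, and since this ratio is in $\Lambda(\ell)$, it is less
than $d_1/6$. Thus, in the word of $\ell$, the $(i+1)$-st letter of the
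first kind exists, and precedes any $(i'+1)$-st letter of the second kind.
In the same way, in the word of $\ell'$, the $(i'+1)$-st letter of the
second kind exists, and precedes any $(i+1)$-st letter of the first kind.
This proves the claim.

So two crossing lines of the same color are fewer than $2^{-s/2}|G|$ places
apart in $G$, in one of the two coordinates. By (F1), two random flags of
$E$ have such lines with probability at most $4\cdot2^{-\lambda s/2}$. By
Lemma~\ref{cross}, each color carries at most a fraction
$16\cdot2^{-\lambda s/(2\chi)}$ of $E$. Summing over the colors completes
the proof.
\end{proof}

A {\em twin} of $\phi=(x,\ell)$ at generation $r$ is a uniformly random flag
$\phi'=(x',\ell)$ of the same line in $I_r(\phi)$. The pair $(\phi,\phi')$ is
exchangeable. By the Cauchy--Schwarz inequality, for every set $\U$ of
pairs,
\begin{equation}\label{cs}
\Pr[(\phi,r)\in\U\mbox{ and }(\phi',r)\in\U]\ge\Pr[\U]^2 .
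\end{equation}
The twins are {\em $K$-separated} if
$|x-x'|\ge100\max\{|I_{r+K}(\phi)|,|I_{r+K}(\phi')|\}$.

\begin{lemma}\label{twins}
For every $\delta>0$ and every sufficiently large $K$, the probability that
$\phi$ and its twin are both active at generation $r$, but are not
$K$-separated, is at most $\delta$.
\end{lemma}

\begin{proof}
Put $X=I_{r+K}(\phi)$ and $X'=I_{r+K}(\phi')$. It suffices to bound the
probability that $(\phi,r)$ is active and $|x-x'|<|X|$. The lemma then
follows by symmetry, after adding $7$ to $K$. By Lemma~\ref{active}(d) we
may assume that $\pi_{r,K}(\phi)\le2^{-gK}$.

Apply Lemma~\ref{list} with $\Gamma=G_r$ and $s=K^2$, for each of the at most
$2b^K$ endpoints $o$ of the columns of depth $r+K$ in $I_r$. By
Lemma~\ref{basic}(e), $|G_{r+K}|\ge2^{-s/2}|G_r|$ except with probability
$O(1/K)$, and by Lemma~\ref{active}(c), $|G_{r+K}|$ is large. So, except with
a further probability $2b^K2^{16-\lambda K^2/(4\chi)}$, the conclusion of
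Lemma~\ref{list} holds for $\phi$, its piece of generation $r+K$, and all
these $o$.

Condition on $r$ and $\phi'$, which determine $\ell$, $G_r$ and $X'$. Suppose
that $X\ne X'$ and $|x-x'|<|X|$, and let $o$ be the endpoint of $X'$ facing
$X$. Then $d_1<|X|$, so $|X|\ge d_2/2$. If $\rho\in\Lambda(\ell)$ lies in
$[d_1/6,6d_2]$, then $X$ has length at least $\rho/12$ and is within distance
$6\rho$ of $o$. Only $O(1)$ disjoint columns have these properties.
Including $X'$ itself, there are thus $O(K^4)$ candidates for $X$. Each
contributes conditional probability at most $2^{-gK}$. All the error terms
tend to $0$ as $K\to\infty$.
\end{proof}

A {\em partner} of $\phi$ at generation $r$ is a uniformly random flag $\psi$
of $E_r$. The partners are {\em $K$-separated} if $|a_\phi-a_\psi|$ is at
least $100$ times the length of each of the two nodes of depth $j_r+K$ that
contain $a_\phi$ and $a_\psi$.

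\begin{lemma}\label{partners}
For every $\delta>0$ and every sufficiently large $K$, the probability that
$\phi$ and its partner are both active at generation $r$, and their lines
cross over $I_r$, but they are not $K$-separated, is at most $\delta$.
\end{lemma}

\begin{proof}
Let $A$ be the node of depth $j_r+K$ containing $a_\phi$. As before, it
suffices to bound the probability that $(\phi,r)$ is active, the lines cross
over $I_r$, and $|a_\phi-a_\psi|<|A|$. Suppose it is at least $\delta$. By
averaging, we can fix one reference flag $\psi$ in each piece, so that the
set $\U$ of pairs $(\phi,r)$ that are in this relation to the reference flag
of their piece has probability at least $\delta$.

Take $K'$ from Lemma~\ref{twins} for the value $\delta^2/4$. By
Lemma~\ref{basic}(e) there is $\eta>0$ such that
$\Pr[\,|E_r|<\eta|E_{r-K'}|\,]\le\delta^2/8$. Neither $K'$ nor $\eta$ depends
on $K$. Let $\phi'$ be a twin of $\phi$ at generation $r-K'$. By (\ref{cs})
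and Lemma~\ref{active}(b), the following holds with probability at least
$\delta^2/2-o(1)$: the twins are $K'$-separated, both belong to $\U$ at
generation $r$, and both satisfy $|E_r|\ge\eta|E_{r-K'}|$.

Let $\psi,\psi'$ be the reference flags of their pieces. By symmetry, at the
cost of a factor of $2$, assume that
$\sigma:=|a_\phi-a_\psi|\ge|a_\phi-a_{\psi'}|$. The flags $\psi,\psi'$ specify
two points of $\gamma$, at horizontal distance at least $0.98|x-x'|$. The
common line of the twins crosses both reference lines over the respective
columns, so it passes within vertical distance $\sigma|x-x'|/100$ of both
points. Hence the slope $a^*$ of the segment joining the points satisfies
$|a_\phi-a^*|\le\sigma/49$. The interval with center $a^*$ and radius
$|a^*-a_\psi|/4$ therefore contains $a_\phi$, and is shorter than
$\sigma<|A|$. So $A$ contains one of its endpoints.

This interval depends only on the two pieces. Given the piece of $\phi$,
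there are at most $1/\eta$ possibilities for the piece of $\phi'$, by
Lemma~\ref{basic}(a), and thus at most $2/\eta$ possibilities for $A$. By
(F2) and Lemma~\ref{active}(c),
$\delta^2/2-o(1)\le(4/\eta)2^{\lambda(1-K)}$, which is false for large $K$.
\end{proof}

\section{The distribution of heights}\label{sec:walk}

We use integer parameters $K$, $C$, $H>K$, and a multiple $R$ of $H$. Fix a
piece of some generation $r_0$, whose node has depth $j^0$. Let $E$ be its
set of flags and let $\nu$ be the uniform probability measure on $E$. We
identify a column $X$ or a node $A$ with the set of flags of $E$ whose
abscissa or slope it contains, and write $X\times A$ for their
intersection. Put
$$\R=\{r_0,r_0+H,\ldots,r_0+R-H\},\qquad
\J=\{j^0,\ldots,j^0+CR\},\qquad T=b^H .$$

\paragraph{Frames.}
A {\em frame} at $(r,j)\in\R\times\J$ is a tuple $(X,X',A,A')$. Here $X,X'$
are columns of depth $r+H$ with a common ancestor of depth $r+H-K$, and
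$A,A'$ are nodes of depth $j+K$ with a common ancestor of depth $j$. Their
left endpoints $\xi,\xi',\alpha,\alpha'$ are required to satisfy
$$t:=|\xi-\xi'|\ge50\max\{|X|,|X'|\},\qquad
\sigma:=|\alpha-\alpha'|\ge50\max\{|A|,|A'|\}.$$
Put $\tau=t\sigma$. The flags of the frame are those of
$(X\cup X')\times(A\cup A')$. At a given $(r,j)$, a flag belongs to at most
$4(3b)^K$ frames.

We measure the height of $\phi=(x,\ell)$ in two ways, by
$w(\phi)=\ell(\xi)$ and by $z(\phi)=\ell(x)-\alpha x$. They are related by
\begin{equation}\label{comm}
z(\phi)+\alpha\xi-w(\phi)=(a_\ell-\alpha)(x-\xi).
\end{equation}
For $\phi\in A$ define
$$V_r(\phi)=\nu\bigl\{\psi\in I_r(\phi)\times A:\
|z(\psi)-z(\phi)|\le\sigma|I_r(\phi)|\bigr\},$$
$$c_r(\phi)=\min\bigl\{|I_r|/|I_{r+H-K}|,\ T\bigr\}.$$
The quantity $V_r$ depends on $(A,A')$ but not on $(X,X')$. It is positive
and nonincreasing in $r$. The next lemma shows that over $H$ generations it
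drops by two separate factors. The factor $c_r$ comes from the even spread
of the heights, and the other factor comes from the branching of the flags
of a line.

\begin{lemma}\label{walk}
Let $K$, $C$ and $\eps_0>0$ be given. If $H$ is sufficiently large, and then
$R$ is sufficiently large, there is a set $Z\subseteq E\times\R\times\J$ of
density at most $\eps_0$ with the following property. Let $(X,X',A,A')$ be a
frame at $(r,j)$, and suppose that\\
(i) $\phi\in X\times A$ satisfies $\pi_{r,H}(\phi)\le2^{-gH}$;\\
(ii) $\phi'\in X'\times A$ has the same line as $\phi$;\\
(iii) the line of $\psi\in X\times A'$ crosses the line of $\phi$ over $X$;\\
(iv) none of $(\phi,r,j)$, $(\phi',r,j)$, $(\psi,r,j)$ is in $Z$.\\
Then $V_r(\phi)\ge\frac18\,2^{gH/2}\,c_r(\phi)\,V_{r+H}(\phi)$.
\end{lemma}

\begin{proof}
We use two more parameters, $0<\eta<1/2$ and an integer $K^*$, and a
translate of the standard dyadic grid on the real line.

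\smallskip\noindent{\it Two martingales.}
Given $(X,X')$, partition the flags of $X\cup X'$ into {\em line cells} of
level $i$. Such a cell is specified by the node $J$ of depth $i$ containing
the slope, and by the grid interval of length in $(t|J|/2,t|J|]$ containing
$w$. Let $p_i(\phi)$ be the fraction of the cell of $\phi$ that lies in $X$.

Given $(A,A')$, partition the flags of $A\cup A'$ into {\em point cells} of
level $i$. Such a cell is specified by the column $I$ of depth $i$ containing
the abscissa, and by the grid interval of length in
$(\sigma|I|/2,\sigma|I|]$ containing $z$. Let $p'_i(\phi)$ be the fraction of
the cell of $\phi$ that lies in $A$.

For a frame at $(r,j)$, the line cells of level $j+K$ and the point cells of
level $r+H$ are {\em fine}. Those of levels $j-K^*$ and $r-K^*$,
respectively, are {\em coarse}. For flags of the frame, the grid interval of
a fine cell has length at most $\tau/50$, and that of a coarse cell has
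length at least $2^{K^*-1}\tau$. On the flags of the frame put
$$e=|p_{j+K}-p_{j-K^*}|+|p'_{r+H}-p'_{r-K^*}| .$$
We place in $Z$ all triples with $r<r_0+K^*$ or $j<j^0+K^*$, and disregard
them from now on. Their density tends to $0$ as $R\to\infty$.

Both families of partitions are nested, so $p_i$ and $p'_i$ are martingales
with values in $[0,1]$. By orthogonality of their increments,
$$\sum_j\int_{X\cup X'}(p_{j+K}-p_{j-K^*})^2\,d\nu\le(K+K^*)\,\nu(X\cup X'),$$
$$\sum_r\int_{A\cup A'}(p'_{r+H}-p'_{r-K^*})^2\,d\nu\le(H+K^*)\,\nu(A\cup A').$$
Average the first inequality over $j\in\J$ and the second over $r\in\R$, and
apply the Cauchy--Schwarz inequality. Since a flag belongs to boundedly many
frames at each $(r,j)$, we get
\begin{equation}\label{err}
\frac1{|\R||\J|}\sum_{r,j}\ \sum_{{\rm frames\ at}\ (r,j)}\int e\,d\nu
=O(R^{-1/2}),
\end{equation}
with a constant that depends only on $b$, $K$, $H$ and $K^*$.

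\smallskip\noindent{\it The exceptional set.}
Given a frame and $\phi\in X\times A$, let $\Delta(\cdot)=|w(\cdot)-w(\phi)|$.
Let $V^*$ be the measure of the flags of $X\times A$ with
$\Delta\le\tau/4$. Let $U$ be the set of flags of the frame with
$\Delta\le5T\tau$, and let $S$ be the set of flags of $I_r\times A$ with
$\Delta\le c_r\tau/2$. We place $(\phi,r,j)$ in $Z$ if one of the following
holds for some frame at $(r,j)$.

\smallskip\noindent
(Z1) $\phi\in X\times A$, $\pi_{r,H}(\phi)\le2^{-gH}$, and
$\nu(S\cap X)>2^{-gH/2}\nu(S)$.

Fix the frame. Each set $S$ is a union of sets of the form ``all flags of one
line in $I_r$''. So the flags satisfying (Z1) within one of their own sets
$S$ have measure at most $2^{-gH}\nu(S)\le2^{-gH/2}\nu(S\cap X)$. These sets
correspond to intervals of values of $w$, so a subfamily covers all such
flags with overlap at most two. The density of (Z1) is therefore
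$O((3b)^K2^{-gH/2})$.

\smallskip\noindent
(Z2) $\phi$ is a flag of the frame, and either the one of $X,X'$ that
contains it occupies less than a fraction $\eta$ of its coarse line cell, or
the one of $A,A'$ that contains it occupies less than a fraction $\eta$ of
its coarse point cell.

Such flags make up at most a fraction $\eta$ of each cell, so the density of
(Z2) is $O((3b)^K\eta)$.

\smallskip\noindent
(Z3) $\phi\in X\times A$, and $w(\phi)$ or $z(\phi)$ is within $10T\tau$ of an
endpoint of the grid interval of the corresponding coarse cell.

Choosing the translate of the grid at random shows that, for some translate,
the density of (Z3) is $O((3b)^KT2^{-K^*})$.

\smallskip\noindent
(Z4) $\phi\in X\times A$ and $\int_Ue\,d\nu>\eta^3V^*/10$.

Over the flags of $X\times A$ with $w$ in an interval of length $\tau/4$, the
integral of $1/V^*$ is at most $1$. By Markov's inequality and a change in the
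order of integration, the flags satisfying (Z4) for a fixed frame have measure
$O(T\eta^{-3}\int e\,d\nu)$. By (\ref{err}), the density of (Z4) tends to $0$
as $R\to\infty$.

\smallskip
Choosing $H$, $\eta$, $K^*$ and $R$, in this order, we make the density of $Z$
at most $\eps_0$. We also take $H\ge K+4$, so that $c_r\ge16$.

\smallskip\noindent{\it Going around the frame.}
Assume (i)--(iv), and let $p$ and $p'$ be the values of the two martingales on
the coarse cells of $\phi$. The flag $\phi'$ lies in the same line cells as
$\phi$. By (iii), $|z(\psi)-z(\phi)|\le2\sigma|X|\le\tau$. As (Z3) fails, $\psi$
lies in the same coarse point cell as $\phi$. As (Z2) fails for all three
flags, $p,p'\in[\eta,1-\eta]$.

Let $\nu_{00},\nu_{10},\nu_{01},\nu_{11}$ be the restrictions of $\nu$ to
$X\times A$, $X'\times A$, $X\times A'$, $X'\times A'$, divided respectively by
$pp'$, $(1-p)p'$, $p(1-p')$, $(1-p)(1-p')$. Let $Q$ be a union of fine line
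cells with node $A$, inside the coarse line cell of $\phi$. Then
$\nu(Q\cap X)=\int_Qp_{j+K}\,d\nu$, and so
\begin{equation}\label{step}
|\nu_{00}(Q)-\nu_{10}(Q)|
=\frac{\bigl|\int_Q(p_{j+K}-p)\,d\nu\bigr|}{p(1-p)p'}
\le\eta^{-3}\int_Qe\,d\nu .
\end{equation}
The same bound compares $\nu_{01}$ with $\nu_{11}$ on unions of fine line cells
with node $A'$. On unions of fine point cells, it compares $\nu_{00}$ with
$\nu_{01}$ (column $X$), and $\nu_{10}$ with $\nu_{11}$ (column $X'$).

Measure heights in units of $\tau$, and assume that
$(\alpha'-\alpha)(\xi'-\xi)>0$; otherwise reverse the height axis. The
right-hand side of (\ref{comm}) is within $0.041$ of $1$ on $X'\times A'$, and
within $0.021$ of $0$ on the other three corners. Take an interval $[u,v]$ of
values of $w$, within distance $T$ of $w(\phi)$, and transport it along
$$\nu_{00}\ \stackrel{w}{\longrightarrow}\ \nu_{10}\
\stackrel{z}{\longrightarrow}\ \nu_{11}\
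\stackrel{w}{\longrightarrow}\ \nu_{01}\
\stackrel{z}{\longrightarrow}\ \nu_{00}.$$
At each arrow we enlarge the interval to a union of fine grid intervals for the
indicated height, and apply (\ref{step}). We then pass to the other height by
(\ref{comm}). All the cells involved lie in $U$ and, as (Z3) fails, in the
coarse cells of $\phi$. Altogether the interval is shifted by $-1$, and is
enlarged at each end by at most $4\cdot0.02+3\cdot0.021+0.041<1/4$. Let $\mu$
be the distribution of $w$ under the restriction of $\nu$ to $X\times A$. As
(Z4) fails, we obtain
$$\mu([u,v])\le\mu([u-\tfrac54,v-\tfrac34])+0.4V^* .$$
Take $v=w(\phi)+\frac14$ and $u\le v-\frac34$, and subtract
$\mu([u,v-\frac34])$ from both sides. Since $\mu((v-\frac34,v])\ge V^*$, this
gives
$$\mu([u-\tfrac54,u))\ge0.6V^* .$$
At least $c_r/4$ disjoint intervals of this form lie within distance $c_r/2$ of
$w(\phi)$. Hence $\nu(S\cap X)\ge c_rV^*/8$ and, as (Z1) fails,
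$\nu(S)\ge2^{gH/2}c_rV^*/8$.

Finally, return to the original units. We have $c_r\tau\le\sigma|I_r|$, and on
$I_r\times A$ the right-hand side of (\ref{comm}) is at most $\sigma|I_r|/50$ in
absolute value. Thus $\nu(S)\le V_r(\phi)$. Likewise, since
$\sigma|X|\le\tau/50$, we have $V_{r+H}(\phi)\le V^*$.
\end{proof}

For anchored flags, on the other hand, the total drop of $V_r$ can hardly
exceed the product of the factors $c_r$. Given $(A,A')$, put
$$Y(\phi)=\prod_{r\in\R}\frac{V_r(\phi)}{c_r(\phi)\,V_{r+H}(\phi)} .$$

\begin{lemma}\label{count}
Let $q\ge1$ and $r_2=r_0+R+2q$. Let $A,A'$ be nodes with $\sigma\ge50|A|$, and
let $F$ be the set of flags of $E$ that are anchored at generation $r_2$ and
satisfy $J_{r_2-1}\subseteq A$. Then
$$\int_FY\,d\nu\le2b^{2q+1}(2b^K)^{R/H}\,\nu(A).$$
\end{lemma}

\begin{proof}
We have $Y\le\nu(A)/(V_{r_0+R}\prod_rc_r)$. Fix a column $X$ of depth $r_0+R$;
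it determines $\prod_rc_r$. It has at most $b^{2q+1}$ descendants of depth
$r_2+1$. By Lemma~\ref{extreme}, on $F\cap X$ the height $z$ is within
$2|X||A|\le\sigma|X|/2$ of one of $2b^{2q+1}$ values. Over the flags near any one
of these values, the integral of $1/V_{r_0+R}$ is at most $1$.

It remains to sum $\prod_r1/c_r$ over the columns $X$. For a column $I_r$, the
sum of $1/c_r\le|I_{r+H-K}|/|I_r|+1/T$ over its descendants of depth $r+H$ is
at most $b^K+1$. So the whole sum is at most $(2b^K)^{R/H}$.
\end{proof}

\paragraph{Proof of Theorem~\ref{zero}.}
Put
$$\beta=\frac g{100\log b},\qquad\delta=\frac{\beta\kappa}{60},\qquad
\theta=\frac{\delta^2}4,\qquad
\zeta=\frac\kappa{16}\left(\frac\kappa{16}\right)^{\chi}.$$
Choose $K$ so that Lemma~\ref{twins} holds with bound $\theta$ and
Lemma~\ref{partners} holds with bound $\zeta/2$. By Lemma~\ref{basic}(e), choose
$C$ so that $\Pr[j_{r+2R}-j_r>CR]\le\kappa/30$ for every fixed $R$. Put
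$\eps_0=\beta^2\theta\zeta/(20C)$. Then take $H$ large, take $R$ large, put
$q=\lfloor\beta R\rfloor$, and finally let $L\to\infty$.

Choose $(\phi,r_0)$ at random, and use the notation above for the piece of
$\phi$ in generation $r_0$. Say that $r\in\R$ is {\em fit} if
$\pi_{r,H}(\phi)\le2^{-gH}$, and a twin of $\phi$ at generation $r+H-K$ is
$K$-separated from $\phi$ with conditional probability at least $\theta$. By
(\ref{cs}) and Lemma~\ref{twins}, the active pairs for which such a conditional
probability is below $\theta$ have probability at most
$\sqrt{2\theta}\le\delta$. By Lemma~\ref{active}(b,d), the probability that
$(\phi,r_0)$ is active and a random $r\in\R$ is unfit is thus at most
$2\delta+o(1)$.

Call $(\phi,r_0)$ {\em good} if it is active, $\phi$ is anchored at generation
$r_2=r_0+R+2q$, $j_{r_0+2R}\in\J$, and at most a fraction $\beta$ of $\R$ is
unfit. By Lemma~\ref{active}(a,b) and Markov's inequality, this has probability
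at least $\kappa/3-\kappa/30-\kappa/30-o(1)\ge\kappa/4$.

Choose $r_1$ uniformly from $\{r_0+R,\ldots,r_0+R+q-1\}$, put $j=j_{r_1}(\phi)$,
and let $\psi$ be a partner of $\phi$ at generation $r_1$. With probability at
least $\kappa/8$, the good flags make up at least a fraction $\kappa/8$ of
$E_{r_1}$. By Lemmas~\ref{active}(c) and~\ref{cross}, with probability at least
$2\zeta$, both $\phi$ and $\psi$ are good and their lines cross over $I_{r_1}$.
By Lemmas~\ref{active}(b) and~\ref{partners}, with probability at least $\zeta$
they are $K$-separated as well. Call this event $\cal E$. On $\cal E$, let $A$
and $A'$ be the nodes of depth $j+K$ containing $a_\phi$ and $a_\psi$.

We next avoid the set $Z$ of Lemma~\ref{walk}. Choose $r\in\R$ at random, and a
twin $\phi'$ at generation $r+H-K$. Given $r_0$, $r$, $\phi$ and $\phi'$, the index
$j$ takes each value with probability at most $1/q$, by Lemma~\ref{basic}(b).
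Each of $\phi,\phi'$ is uniform in $E$, and $(\psi,r,j)$ has the same distribution
as $(\phi,r,j)$. So each of the three triples lies in $Z$ with probability at most
$\eps_0|\J|/q\le2C\eps_0/\beta$. Call a fit $r$ {\em spoiled} if $Z$ contains the
triple of $\phi$, or that of $\psi$, or those of all the $K$-separated twins. The
expected fraction of spoiled indices is at most
$(2+1/\theta)\,2C\eps_0/\beta\le\beta\zeta/3$. Hence, with probability at least
$2\zeta/3$, the event $\cal E$ occurs and at most a fraction $2\beta$ of $\R$ is
unfit or spoiled.

In this case, for every other $r\in\R$, the columns of depth $r+H$ of $\phi$ and
of a suitable twin form a frame with $A$ and $A'$, and Lemma~\ref{walk} applies.
Condition (iii) holds because $I_{r_1}\subseteq I_{r+H}$. For the unfit and
spoiled $r$ we use $V_r\ge V_{r+H}$ and $c_r\le b^H$. For large $H$ this gives
\begin{equation}\label{big}
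\log Y(\phi)\ge(1-2\beta)\frac RH\left(\frac{gH}2-3\right)-2\beta R\log b
\ge\frac{gR}4 .
\end{equation}
Moreover $r_2-1\ge r_1+K$, so $J_{r_2-1}\subseteq A$, and $\phi$ belongs to the
set $F$ of Lemma~\ref{count}.

For large $H$ and $R$, the bound in Lemma~\ref{count} is at most
$2^{gR/8}\nu(A)$. Apply Markov's inequality, and sum over $j\in\J$, over the
nodes $A$ of depth $j+K$, and over the at most $3^K$ choices of $A'$. The
probability that $\phi\in F$ and (\ref{big}) holds, for some such choice, is at
most $(CR+1)3^K2^{-gR/8}$. For large $R$ this is less than $2\zeta/3$. This
contradiction shows that $\kappa=0$. $\Box$

\section{Applications}\label{sec:app}

\paragraph{Proof of Theorem~\ref{main}.}
By Theorem~\ref{zero}, $n$ lines have $O(n^{1+\eps})$ swaps, for any $k$. To make
the bound sensitive to $k$ we follow Agarwal et al.~\cite{AACS}. By the shallow
cutting lemma~\cite{Ma}, the points with at most $k$ lines below them can be
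covered by $O(n/k)$ vertical trapezoids, unbounded from below, each met by $O(k)$
lines. All the lines through or below a swap meet the trapezoid that contains it,
so it is also a swap, with the same $k$, for the lines meeting that trapezoid.
Hence there are $O((n/k)k^{1+\eps})=O(nk^\eps)$ swaps.

Each vertex of the $k$-level is a swap for $k$ or for $k-1$. Under duality, a
$k$-set is the set of the $k$ lowest or the $k$ highest lines at some abscissa.
These sets change only at swaps of the arrangement or of its reflection. Both
assertions follow. $\Box$

\paragraph{Constructing levels and testing shallowness.}
Edelsbrunner and Welzl~\cite{EW} construct a level with $v$ vertices in
$O(n\log n+v\log^2n)$ time. Deciding whether a halfplane is $k$-shallow amounts
to comparing its dual point with one of two levels, which is a binary search.

\begin{corollary}
Any level in an arrangement of $n$ lines can be constructed in $O^*(n)$ time.
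Given $n$ points in the plane and $k\ge1$, one can build in $O^*(n)$ time a
structure of size $O(nk^\eps)$ that decides in $O(\log n)$ time whether a query
halfplane is $k$-shallow.
\end{corollary}

\paragraph{Ham-sandwich cuts.}
Lo, Matou\v{s}ek and Steiger~\cite{LMS} compute a ham-sandwich cut in dimension
$d\ge3$ in time proportional to the worst-case cost of constructing a level in
dimension $d-1$.

\begin{corollary}
A plane that simultaneously bisects three point sets in ${\mathbb R}^3$, of
total size $n$, can be found in $O^*(n)$ time.
\end{corollary}

\section{Conclusion}

We have shown that a level in an arrangement of lines has near-linear complexity.
The proof is by contradiction, and gives no explicit rate. It remains open whether
T\'oth's bound $ne^{\Omega(\sqrt{\log k})}$ is the truth. The argument uses
straightness in an essential way, through identity (\ref{comm}), so it does not
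apply to pseudolines. It would be interesting to extend it to algebraic curves,
which would cover shallow semi-algebraic ranges with two degrees of freedom, and
to $k$-sets in higher dimensions.

\end{document}
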